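# Low-distortion Embeddings of Graph Metrics into Spanning Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

We study embeddings of unweighted graph metrics into trees of unbounded degree, mainly when the host must be a spanning tree of the graph. Let $\sigma(G)$ be the least distortion with which an $n$-vertex graph $G$ embeds into one of its spanning trees. Computing $\sigma(G)$ is the classical tree spanner problem.

- We give a polynomial time $O(\log n/\log\log n)$-approximation algorithm for graphs with $\sigma(G)\le(\log n)^{1-\varepsilon}$. In this range it improves on the $O(\log n)$ ratio of Emek and Peleg [SODA 2004].

- We show that this ratio is optimal. Unless NP has algorithms of running time $2^{n^\delta}$ for every $\delta>0$, no polynomial time algorithm distinguishes $\sigma(G)\le5$ from $\sigma(G)=\Omega(\log n/\log\log n)$. Every constant ratio is NP-hard. The previous hardness factor was $2-\varepsilon$.

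- We prove that deciding whether $\sigma(G)\le3$ is NP-complete. This was the last open case in the classification of Cai and Corneil [SIAM J. Discrete Math. 1995].

We also show that embedding into a prescribed tree of unbounded degree is NP-complete for every fixed integer distortion $d\ge2$, which answers a question of Fellows *et al.*

## 1 Introduction

Let $G=(V,E)$ be a connected unweighted graph on $n$ vertices, with shortest path distance $D_G$. A map $f$ from $V$ to the vertices of a tree $T$ is an *embedding of distortion at most $d$* if
$$D_G(u,v)\le D_T(f(u),f(v))\le d\cdot D_G(u,v)\qquad\text{for all }u,v\in V.$$
If $T$ is a spanning tree of $G$, the identity map is an embedding of distortion $\max_{uv\in E}D_T(u,v)$. This number is the *stretch* of $T$, and a spanning tree of stretch at most $t$ is a *tree $t$-spanner*. We write $\sigma(G)$ for the minimum stretch of a spanning tree of $G$. For $K\subseteq V$, $N(K)$ is the set of vertices outside $K$ with a neighbor in $K$. Logarithms are binary unless a base is shown.

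Fellows, Fomin, Lokshtanov, Losievskaja, Rosamond and Saurabh [10] proved that embedding $G$ into the line, or into a given tree of bounded degree, is fixed parameter tractable in the distortion. They asked what happens for trees of unbounded degree. The answer depends on how the tree is chosen. If any tree metric may be used, the optimal distortion can be approximated within a constant factor [2, 4]. In network applications, however, the tree has to consist of links of the network. This restriction can increase the distortion by a factor of order $\log n$ [2, 13], and its algorithmic cost has been much less clear.

Cai and Corneil [3] showed that a tree $t$-spanner can be found in polynomial time for $t\le2$, and that the problem is NP-complete for every $t\ge4$. It is fixed parameter tractable on graphs of bounded degree [11] and on apex-minor-free graphs [6]. For general graphs, Emek and Peleg [8] gave an $O(\log n)$-approximation of $\sigma(G)$, and Dragan and Köhler [7] obtained the same ratio by a different method. To our knowledge, the strongest hardness factor has been $2-\varepsilon$ [14]. Papoutsakis [19] proved nearly logarithmic hardness for a restricted problem, in which the tree must belong to a class that generalizes the breadth first search trees from a given vertex.

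Suppose that $G$ has a spanning tree of constant stretch. Can we find one of constant stretch, or at least one of stretch $o(\log n)$? Our first result answers the second question positively.

**Theorem 1.1.** *Given $G$ and integers $t\ge1$ and $q\ge2$, in time $2^{O(tq\log q)}n^{O(1)}$ we can either conclude that $\sigma(G)>t$ or find a spanning tree of stretch at most $32t(2+\log_q n)$. In particular, for every fixed $\varepsilon>0$ there is a polynomial time $O(\log n/\log\log n)$-approximation algorithm for graphs with $\sigma(G)\le(\log n)^{1-\varepsilon}$.*

Our main result is that nothing better is possible, even for stretch five. Let $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

**Theorem 1.2.** *Consider the problem of distinguishing graphs with $\sigma(G)\le5$ from graphs with $\sigma(G)>g(n)$.*

1. *For every constant $g\ge5$ the problem is NP-hard.*
2. *For $g(n)=(\log n)^{1-\varepsilon}$, with $0<\varepsilon<1$ fixed, it has no polynomial time algorithm unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$.*
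3. *If $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, there is a constant $c>0$ such that it has no polynomial time algorithm for $g(n)=c\log n/\log\log n$.*

Part 1 excludes every approximation algorithm whose ratio depends only on the optimum, even if its running time is $n^{h(\sigma(G))}$ for an arbitrary function $h$. The assumption in part 3 is far weaker than the Exponential Time Hypothesis. It is not affected by the recently reported refutations of that hypothesis, which are discussed in [16].

Under this assumption, Theorems 1.1 and 1.2 determine the best polynomial time ratio, up to a constant factor, on graphs with $\sigma(G)\le(\log n)^{1-\varepsilon}$. On arbitrary graphs a factor of $\log\log n$ remains between our lower bound and the algorithm of [8].

What about the exact problem? Cai and Corneil left the case $t=3$ open. It is polynomial on planar graphs [9], and also when the tree is required to have diameter at most five [18]. We are not aware of an earlier resolution of the general case.

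**Theorem 1.3.** *Deciding whether a graph has a tree $3$-spanner is NP-complete, even for graphs of radius two.*

Finally, a short packing argument settles the question of [10] in the form where the host tree is part of the input.

**Theorem 1.4.** *For every fixed integer $d\ge2$, it is NP-complete to decide whether a given graph embeds into a given tree with distortion at most $d$.*

## 2 An Algorithm for Embedding Graphs into Spanning Trees

The algorithm grows a subtree $S$ of $G$. For each component of $G-V(S)$, it keeps track of how far apart the neighbors of that component lie in $S$. Adding a few layers of vertices increases this distance by $O(t)$.

An optimal tree shows that the increase can be avoided: the layers can be attached so that the entire boundary of each remaining component descends from a single old vertex. We achieve this for the fewer than $q$ largest components. The other components do pay $O(t)$, but they shrink by a factor of $q$, so they pay at most $\log_q n$ times.

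### 2.1 Layers around a Connected Set

In this subsection $T^*$ is a tree $t$-spanner of $G$, and $Z$ is a nonempty proper subset of $V$ such that $G[Z]$ is connected. Put
$$\lambda(v)=D_G(v,Z),\qquad h(v)=D_{T^*}(v,Z).$$
Then $\lambda\le h$. For every $v\notin Z$, fix as its *parent* a neighbor in $T^*$ with a smaller value of $h$. Following parents from $v$ leads, in $h(v)$ steps, to a vertex of $Z$ that we call $\operatorname{root}(v)$. For $v\in Z$ we set $\operatorname{root}(v)=v$.

**Observation 2.1.** *Let $W$ be a walk in $G$ from $a$ to $b$. Every vertex on the $a$–$b$ path of $T^*$ is within distance $t/2$ in $T^*$ of a vertex of $W$.*

*Proof.* Replace each edge of $W$ by the path of $T^*$ between its endpoints, which has length at most $t$. The result is a walk from $a$ to $b$ in a tree, so it contains the $a$–$b$ path. □

**Lemma 2.2.** *If $uv\in E$ and $h(u)>2t$, then $\operatorname{root}(u)=\operatorname{root}(v)$.*

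*Proof.* Let $\hat Z$ be the smallest subtree of $T^*$ that contains $Z$. Applying Observation 2.1 to walks inside $G[Z]$ gives $h\le t/2$ on $\hat Z$. The $u$–$v$ path of $T^*$ has length at most $t$, so $h>t$ on this path and it avoids $\hat Z$.

Thus $u$ and $v$ lie in the same component of $T^*-V(\hat Z)$. A single edge of $T^*$ leaves this component. The sequences of parents from $u$ and from $v$ both use this edge, and they coincide afterwards. □

**Definition 2.3.** *A* core *is the vertex set of a component of $G[\{v:\lambda(v)>2t\}]$. A* pocket *is the vertex set of a component of $G[\{v:\lambda(v)>5t\}]$.*

Cores and pockets do not depend on $T^*$, so the algorithm can compute them. If $K$ is a pocket, then $\lambda=5t$ on $N(K)$, and $K\cup N(K)$ lies in one core. By Lemma 2.2, all vertices of a core have the same root.

The next lemma is a variant of the diameter bound for layering partitions in [4].

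**Lemma 2.4.** *Let $K$ be a pocket. Any two vertices $a,b\in N(K)$ are joined by a path of length at most $4t$ inside the core containing $K$.*

*Proof.* Let $c$ be a vertex on the $a$–$b$ path of $T^*$. There is a walk from $a$ to $b$ through $K$, and $\lambda\ge5t$ on this walk. Observation 2.1 therefore gives $\lambda(c)\ge9t/2$.

Now take the walk that follows a shortest path from $a$ to $Z$, continues inside $G[Z]$, and follows a shortest path from $Z$ to $b$. It contains a vertex $c'$ within distance $t/2$ of $c$. Since $\lambda(c')\ge4t$, the vertex $c'$ lies on one of the two shortest paths, within distance $t$ of $a$ or of $b$.

So every vertex on the $a$–$b$ path of $T^*$ is within distance $3t/2$ in $G$ of $a$ or of $b$. Looking at a place where this path passes from the first kind of vertex to the second, we get $D_G(a,b)\le3t+1\le4t$. Every vertex on a shortest $a$–$b$ path of $G$ is then within distance $2t$ of $a$ or of $b$. Hence $\lambda\ge3t$ on that path, and it stays in the core. □

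**Lemma 2.5.** *Let $K$ be a pocket and $a\in N(K)$. There is a walk $W(a)$ of length at most $7t$ from $a$ to $\operatorname{root}(a)$ such that all its vertices have the same root as $a$, and only its last vertex is in $Z$.*

*Proof.* Follow a shortest path of $G$ from $a$ towards $Z$, and stop at the first vertex with $h\le2t$. This takes at most $5t$ steps, and by Lemma 2.2 the root does not change. Then follow parents, which takes at most $2t$ further steps. □

### 2.2 Growing the Tree

Let $S$ be a nonempty subtree of $G$, and let $C$ be the vertex set of a component of $G-V(S)$. Then $N(C)\subseteq V(S)$. The *tension* of $C$ is
$$\tau(C)=\max_{a,b\in N(C)}D_S(a,b).$$
The set $Z=V\setminus C$ induces a connected graph, because every other component of $G-V(S)$ has a neighbor in $S$. We define $\lambda$, cores and pockets with respect to this $Z$.

Call a pocket *heavy* if it has more than $|C|/q$ vertices. Let $K_1,\dots,K_k$ be the heavy pockets. Note that $k<q$.

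**Definition 2.6.** *A coloring $\chi:C\to\{1,\dots,q\}$ is* good *if*

1. *for every $j$, all vertices of $K_j\cup N(K_j)$ have the same color, which we call the color of $K_j$; and*
2. *for every color $i$ there is a vertex $b_i\in N(C)$ such that, whenever $K_j$ has color $i$, every vertex of $N(K_j)$ is within distance $11t$ of $b_i$ in the graph $G_i=G[\chi^{-1}(i)\cup\{b_i\}]$.*

We can test in polynomial time whether a coloring is good, since each $b_i$ can be chosen independently of the others.

To find a good coloring we use color coding [1], with the following theorem of Naor, Schulman and Srinivasan [17]. For a set $C$ and an integer $\ell$, one can construct in time $2^{O(\ell)}|C|^{O(1)}$ a family of maps $C\to\{1,\dots,\ell\}$ such that every subset of $C$ of size at most $\ell$ is mapped injectively by some member of the family.

**Lemma 2.7.** *If $\sigma(G)\le t$, then a good coloring exists and can be found in time $2^{O(tq\log q)}n^{O(1)}$.*

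*Proof.* Fix a vertex $a_j\in N(K_j)$ for every $j$, and let $\ell=7tq$. Compose each member of the family above with each map $\{1,\dots,\ell\}\to\{1,\dots,q\}$. This gives $2^{O(tq\log q)}n^{O(1)}$ colorings of $C$, and every coloring of at most $\ell$ vertices extends to one of them.

We process each of these colorings as follows. For $j=1,\dots,k$ in turn, repaint the whole core containing $K_j$ with the current color of $a_j$. Then test whether the result is good.

We show that one of the tests succeeds. Fix a tree $t$-spanner $T^*$, and assign distinct colors to the distinct vertices among $\operatorname{root}(a_1),\dots,\operatorname{root}(a_k)$. Let $W$ be the set of vertices of $C$ on the walks $W(a_1),\dots,W(a_k)$ of Lemma 2.5. Since $|W|\le7tk\le\ell$, one of our colorings gives every vertex of $W$ the color of its root.

All vertices of a core have the same root, so repainting changes the color of no vertex of $W$. Afterwards the core containing $K_j$ has the color of $\operatorname{root}(a_j)$. This proves condition 1.

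For condition 2, let $b_i$ be the root with color $i$; for an unused color, choose $b_i\in N(C)$ arbitrarily. If $K_j$ has color $i$, then $W(a_j)$ is a walk of length at most $7t$ in $G_i$ from $a_j$ to $b_i$. By Lemma 2.4, every vertex of $N(K_j)$ is within distance $4t$ of $a_j$ in $G_i$. □

Given a good coloring, we *extend $S$ into $C$* in two phases.

1. For each color $i$, add a breadth first search tree of $G_i$ rooted at $b_i$ and truncated at depth $11t$. These trees have no common vertex in $C$.
2. Add the remaining vertices $v\in C$ with $\lambda(v)\le5t$, in order of increasing $\lambda$. Attach each one to a neighbor with a smaller value of $\lambda$.

Each new vertex is attached by one edge to a vertex that is already present, so $S$ remains a tree. Every new vertex is within distance $11t+5t=16t$ in $S$ of a vertex of $N(C)$. Consequently,
$$D_S(u,v)\le\tau(C)+32t\quad\text{whenever each of }u,v\text{ is new or belongs to }N(C).\tag{1}$$

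**Lemma 2.8.** *After the extension, let $C'\subseteq C$ be the vertex set of a component of $G-V(S)$. Then either $\tau(C')\le22t$, or $|C'|\le|C|/q$ and $\tau(C')\le\tau(C)+32t$.*

*Proof.* All vertices of $C$ with $\lambda\le5t$ have been added, so $C'$ lies in a pocket $K$. The set $N(C')$ is contained in $K\cup N(K)$ and consists of new vertices. If $K$ is not heavy, the second alternative follows from (1).

Suppose that $K$ is heavy and has color $i$. The vertices of $N(K)$ belong to the search tree of color $i$, by Definition 2.6. A vertex of $K$ can only have been added in the first phase, and then it belongs to the same search tree. So all of $N(C')$ is within distance $11t$ of $b_i$ in $S$. □

*Proof.* [**of Theorem 1.1**] Start with $S$ equal to a single vertex. While $S$ is not spanning, pick a component $C$ of $G-V(S)$ and run the procedure of Lemma 2.7. If it finds no good coloring, report that $\sigma(G)>t$. Otherwise extend $S$ into $C$. Every extension adds a vertex, so there are fewer than $n$ iterations, and the running time follows.

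An extension into $C$ changes neither the other components nor their tensions. Initially all tensions are zero. By Lemma 2.8 and induction, every component $C$ that arises satisfies
$$\tau(C)\le32t\bigl(1+\log_q(n/|C|)\bigr).$$
Consider an edge $uv$, and the first extension after which both $u$ and $v$ are in $S$. Inequality (1) applies to $u$ and $v$ at that moment. Hence $D_S(u,v)\le32t(2+\log_q n)$.

For the last assertion, take $q=\max\{2,\lfloor(\log n)^{\varepsilon/2}\rfloor\}$ and try $t=1,2,\dots$ until a tree is returned. This happens for some $t\le\sigma(G)$. For $t\le(\log n)^{1-\varepsilon}$ we have $tq\log q=O(\log n)$, so the running time is polynomial. □

## 3 Embedding into Spanning Trees is Hard to Approximate

We reduce from SET SPLITTING, which is NP-complete [12, 15]. The input is a set $X$ and a nonempty family $\mathcal F$ of nonempty subsets of $X$. The instance is *splittable* if $X$ can be partitioned into two parts that both meet every member of $\mathcal F$. Let $s=|X|+|\mathcal F|$.

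We use a recursive gadget with two terminals. Recursions that gain a constant amount of stretch per level appear in the lower bound of [13] and in the reduction of [19]. Encoding a choice by attaching a vertex to one of two terminals is familiar from the hardness of finding two disjoint connected subgraphs [20].

The difficulty in combining these ideas is that an arbitrary spanning tree may use the inner gadgets as connections, and so avoid the choice altogether. We prevent this by placing the inner gadgets in series, which makes any such connection long.

We define graphs $H_0,H_1,\dots$, each with two *terminals* $u$ and $v$. The graph $H_0$ is the edge $uv$. For $i\ge1$, the graph $H_i$ is built as follows.

- Take the terminals $u$ and $v$. For every element of $X$, add an *element vertex* adjacent to both terminals.
- For every $F\in\mathcal F$ and every terminal $a\in\{u,v\}$, add a *chain* $P(F,a)$. It has new vertices $p_1,\dots,p_i$, each adjacent to the element vertices of all members of $F$. We put $p_0=a$.
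- For every chain and every $j=1,\dots,i$, add a new copy of $H_{i-1}$ with terminals $p_{j-1}$ and $p_j$.

For $r\ge1$, the graph $G^{(r)}$ consists of an edge $uv$ and two copies of $H_r$, both with terminals $u$ and $v$. Below, a *copy* means any copy of any $H_i$ created during this construction. All edges at a non-terminal vertex of a copy belong to that copy.

Let $e_i$ be the number of edges of $H_i$. Then $e_i\le2|X|+2|\mathcal F|\,i\,(|X|+e_{i-1})$, and hence $e_r\le s(3sr)^r$. So there is an absolute constant $\alpha$ such that $G^{(r)}$ has
$$n\le(sr)^{\alpha r}\tag{2}$$
vertices. It can be constructed in time polynomial in this bound.

**Lemma 3.1.** *If $(X,\mathcal F)$ is splittable, then $\sigma(G^{(r)})\le5$.*

*Proof.* Fix a splitting of $X$. We build a spanning tree $T$ from the outside in, maintaining that the terminals of each copy are at distance at most two in $T$. Start with the edge between the terminals of $G^{(r)}$.

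Consider a copy of $H_i$, $i\ge1$, with terminals $u$ and $v$. Call the two parts of the splitting $X_u$ and $X_v$. Attach the element vertices of $X_u$ to $u$, and those of $X_v$ to $v$. For each chain $P(F,a)$, choose an element $x\in F\cap X_a$ and attach all of $p_1,\dots,p_i$ to its element vertex. Then $p_0,\dots,p_i$ are all neighbors of this vertex in $T$, so the invariant holds for the inner copies.

Every vertex is attached once, to an earlier vertex, so $T$ is a spanning tree. The edge of a copy of $H_0$ has stretch at most $2$. An edge between an element vertex and a terminal has stretch at most $1+2=3$. A vertex $p_j$ with $j\ge1$ is at distance two from a terminal, and an element vertex is at distance one from a terminal. So an edge between them has stretch at most $2+2+1=5$. □

For the converse, fix an arbitrary spanning tree $T$ of $G^{(r)}$. A path between the terminals of a copy either lies entirely in that copy or uses none of its edges. We call the copy *open* if the path of $T$ between its terminals uses none of its edges.

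**Lemma 3.2.** *Suppose that $(X,\mathcal F)$ is not splittable. If $H$ is an open copy of $H_i$ with terminals $u$ and $v$, then $T$ has stretch at least $D_T(u,v)+i$.*

*Proof.* We use induction on $i$. For $i=0$ the claim holds because $uv$ is an edge.

Let $i\ge1$. The edges of $T$ in $H$ form a forest. Every vertex of $H$ is connected in this forest to a terminal, and the two terminals are not connected because $H$ is open. So the forest consists of two trees $T_u\ni u$ and $T_v\ni v$. For $a\in T_u$ and $b\in T_v$, the $a$–$b$ path of $T$ runs from $a$ to $u$, then outside $H$ to $v$, and then to $b$. Thus
$$D_T(a,b)=D_T(a,u)+D_T(u,v)+D_T(v,b).\tag{3}$$

The two trees partition the element vertices of $H$. Since the instance is not splittable, the element vertices of some $F\in\mathcal F$ all lie in the same tree. By symmetry, assume that this tree is $T_v$. Consider the chain $P(F,u)$, with vertices $p_0=u,p_1,\dots,p_i$.

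Suppose first that some $p_j$ lies in $T_v$, and take the smallest such $j$. Then $j\ge1$ and $p_{j-1}\in T_u$. Since $p_j\ne v$, equation (3) gives $D_T(p_{j-1},p_j)\ge D_T(u,v)+1$. The path of $T$ between $p_{j-1}$ and $p_j$ uses an edge outside $H$, so the copy of $H_{i-1}$ with these terminals is open. By induction, $T$ has stretch at least $D_T(u,v)+1+(i-1)$.

Otherwise $p_i\in T_u$, and the path of $T_u$ from $p_i$ to $u$ avoids the element vertices of $F$. The chain, together with its inner copies, is joined to the rest of $H$ only through $u$ and these element vertices. So the path must visit $p_{i-1},\dots,p_1$, and $D_T(p_i,u)\ge i$. Take an element vertex $x$ of $F$. Then $p_ix$ is an edge, and (3) gives $D_T(p_i,x)\ge i+D_T(u,v)$. □

**Lemma 3.3.** *If $(X,\mathcal F)$ is not splittable, then $\sigma(G^{(r)})>r$.*

*Proof.* In any spanning tree, the path between the terminals of $G^{(r)}$ uses edges of at most one of the two copies of $H_r$. The other copy is open, and Lemma 3.2 applies to it. □

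*Proof.* [**of Theorem 1.2**] By Lemmas 3.1 and 3.3, an algorithm for the gap problem decides SET SPLITTING whenever $r\ge g(n)$. We may assume that $s$ is larger than any given constant.

For part 1, take $r=\lceil g\rceil$. By (2), the reduction runs in polynomial time.

For part 2, let $a=\lceil1/\varepsilon\rceil$ and $r=\lceil(\log s)^a\rceil$. Then $\log n=O((\log s)^{a+1})$. Since $(a+1)(1-\varepsilon)<a$, we have $(\log n)^{1-\varepsilon}\le r$ for large $s$. A polynomial time algorithm for the gap problem would therefore solve SET SPLITTING in time $2^{(\log s)^{O(1)}}$.

For part 3, the assumption and NP-completeness give a constant $\delta>0$ such that SET SPLITTING cannot be solved in time $2^{O(s^\delta)}$. Take $r=\lceil s^{\delta/2}\rceil$. By (2),
$$\log n\le\beta\,r\log r,\qquad\text{where }\beta=\alpha(1+2/\delta).$$
Hence $\log n/\log\log n\le\beta r$ for large $s$, and $g(n)\le r$ if we choose $c=1/\beta$. A polynomial time algorithm for the gap problem would solve SET SPLITTING in time $2^{O(s^{\delta/2}\log s)}$, a contradiction. □

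The algorithm and the reduction also match when the target stretch is a constant.

**Corollary 3.4.** *Assume that $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. There is a constant $\gamma>0$ such that, for all fixed integers $t\ge5$ and $k\ge128t$, distinguishing $\sigma(G)\le t$ from $\sigma(G)>k$ is possible in time $2^{O(n^{65t/k})}$ but not in time $2^{O(n^{\gamma/k})}$.*

*Proof.* Theorem 1.1 with $q=\lceil n^{64t/k}\rceil$ gives stretch at most $64t+k/2\le k$ within the stated time. For the lower bound take $r=k$, so that $n\le s^{2\alpha k}$ for $s\ge k$. With $\delta$ as in the preceding proof, $\gamma=\delta/(2\alpha)$ suffices. □

## 4 Embedding Graphs into Trees with Small Distortion

### 4.1 Spanning Trees of Stretch Three

We reduce from 3-SAT. Let $\varphi$ be a formula in which every clause has three literals. The graph $G_\varphi$ has one central vertex $x$. For every clause it has a *gadget* on nine vertices $y_i,z_i,w_i$, $i\in\{1,2,3\}$, where $w_i$ represents the $i$-th literal of the clause. The edges of a gadget are

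- $xy_i$, $xw_i$, $w_iy_i$ and $w_iz_i$, for every $i$;
- $y_iy_j$, $z_iz_j$ and $y_iz_j$, for all $i\ne j$.

In addition, we join two $w$-vertices of different gadgets by a *conflict edge* if they represent complementary literals. Every vertex is within distance two of $x$.

We root each spanning tree at $x$, and *depth* means distance from $x$ in the tree. A *branch* is a component of the tree after deleting $x$, and its *top* is its vertex of depth one.

**Lemma 4.1.** *If $\varphi$ is satisfiable, then $G_\varphi$ has a tree $3$-spanner.*

*Proof.* Fix a satisfying assignment and select one true literal in each clause. We describe the tree in a gadget whose first literal is selected; the other cases are symmetric. Attach $y_1,w_2,w_3$ to $x$. Attach $y_2,y_3,z_2,z_3,w_1$ to $y_1$. Finally, attach $z_1$ to $y_2$.

The branch with top $y_1$ has diameter three, so the edges inside it have stretch at most three. Every neighbor of $x$ in $G_\varphi$ has depth at most two. The remaining edges of the gadget are $w_jy_j$ and $w_jz_j$ for $j=2,3$, and each joins a vertex of depth one to a vertex of depth two.

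A conflict edge has at most one selected endpoint. So one endpoint has depth one and the other has depth at most two. □

**Lemma 4.2.** *If $G_\varphi$ has a tree $3$-spanner, then $\varphi$ is satisfiable.*

*Proof.* Let $T$ be a tree $3$-spanner. The distance in $T$ between vertices of different branches is the sum of their depths. This gives the following rule.

> (∗) Two adjacent vertices of $G_\varphi-x$ whose depths sum to at least four lie in the same branch.

Fix a gadget. The vertices $z_1,z_2,z_3$ are pairwise adjacent, and they have depth at least two because they are not adjacent to $x$. By (∗) they lie in one branch $B$. Let $b$ be the top of $B$.

We first show that $b$ belongs to the gadget. Suppose not. Then no $z_i$ is adjacent to $b$, so all three have depth at least three. Each $y_i$ and each $w_i$ is adjacent to some $z_j$, so by (∗) the whole gadget lies in $B$, at depth at least two.

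The parent of $y_i$ is therefore not $x$, and so it lies in the gadget. Thus $y_i$ has depth at least three. Its depth is exactly three, since $xy_i$ is an edge. The parent of $y_i$ then has depth two, so it is neither a $y$-vertex nor a $z$-vertex. It must be $w_i$. But now $y_1$ and $y_2$ are adjacent vertices of depth three with different parents, and $D_T(y_1,y_2)=4$. This is a contradiction.

So $b$ is a $y$-vertex or a $w$-vertex of the gadget. In either case some $z_i$ is not adjacent to $b$, and this $z_i$ has depth at least three. By (∗), its neighbor $w_i$ lies in $B$. Moreover $w_i\ne b$, because $w_i$ is adjacent to $z_i$. Hence $w_i$ has depth at least two. Select this vertex.

The selected vertices of different gadgets lie in different branches, since the tops of these branches are in different gadgets. They all have depth at least two, so by (∗) no conflict edge joins two of them. We can therefore set all selected literals to true, and this satisfies every clause. □

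The stretch of a given spanning tree can be computed in polynomial time, so the problem is in NP. Lemmas 4.1 and 4.2 now prove Theorem 1.3.

### 4.2 A Prescribed Host Tree

*Proof.* [**of Theorem 1.4**] Membership in NP is clear. We reduce from BIN PACKING with numbers written in unary, which is NP-complete [12]. Let the items have positive integer sizes $a_1,\dots,a_p$, and let there be $m$ bins of capacity $B$. Put $M=md+1$.

The graph $G$ consists of disjoint cliques of sizes $Ma_1,\dots,Ma_p$, together with one vertex adjacent to all the others. The tree $T$ has a root and, for each bin, a path of length $d-1$ starting at the root. At the far end of this path we attach $MB$ leaves, the *slots* of the bin. Fewer than $M$ vertices of $T$ are not slots.

Given a packing, map the universal vertex to the root, and map the cliques injectively to slots of their bins. Any two images are at distance at least two, while $G$ has diameter at most two. The endpoints of each edge are mapped at most $d$ apart. So the distortion is at most $d$.

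Conversely, take an embedding of distortion at most $d$. It is injective, so every clique uses at least one slot. Slots of different bins are at distance $2d>d$, so all slots used by one clique belong to the same bin. Put the corresponding item in that bin. The cliques assigned to a bin have fewer than $MB+M$ vertices in total, so their items have total size at most $B$. □

## 5 Concluding Remarks and Open Problems

An unweighted graph can be embedded into an unrestricted tree metric with distortion within a constant factor of the optimum. We have shown that this fails when the tree must use the edges of the graph. If $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, then for every fixed $t\ge5$ the best stretch that polynomial time can guarantee on graphs with a tree $t$-spanner is $\Theta(\log n/\log\log n)$. For the exact problem, the boundary between polynomial time and NP-completeness lies between stretch two and stretch three.

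Two questions remain.

- Is there a polynomial time $O(\log n/\log\log n)$-approximation with no restriction on $\sigma(G)$? The only step of our algorithm that is exponential in $t$ is the search for short disjoint connections in Lemma 2.7.
- If a graph has a tree $3$-spanner, or a tree $4$-spanner, can a spanning tree of constant stretch be found in polynomial time?

## References

[1] N. Alon, R. Yuster and U. Zwick. Color-coding. *J. ACM* 42, 1995.

[2] M. Bădoiu, P. Indyk and A. Sidiropoulos. Approximation algorithms for embedding general metrics into trees. *SODA*, 2007.

[3] L. Cai and D. G. Corneil. Tree spanners. *SIAM J. Discrete Math.* 8, 1995.

[4] V. Chepoi, F. F. Dragan, I. Newman, Y. Rabinovich and Y. Vaxès. Constant approximation algorithms for embedding graph metrics into trees and outerplanar graphs. *Discrete Comput. Geom.* 47, 2012.

[6] F. F. Dragan, F. V. Fomin and P. A. Golovach. Spanners in sparse graphs. *J. Comput. Syst. Sci.* 77, 2011.

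[7] F. F. Dragan and E. Köhler. An approximation algorithm for the tree $t$-spanner problem on unweighted graphs via generalized chordal graphs. *Algorithmica* 69, 2014.

[8] Y. Emek and D. Peleg. Approximating minimum max-stretch spanning trees on unweighted graphs. *SIAM J. Comput.* 38, 2008. Preliminary version in *SODA*, 2004.

[9] S. P. Fekete and J. Kremer. Tree spanners in planar graphs. *Discrete Appl. Math.* 108, 2001.

[10] M. Fellows, F. V. Fomin, D. Lokshtanov, E. Losievskaja, F. Rosamond and S. Saurabh. Parameterized low-distortion embeddings – Graph metrics into lines and trees. arXiv:0804.3028, 2008.

[11] F. V. Fomin, P. A. Golovach and E. J. van Leeuwen. Spanners of bounded degree graphs. *Inf. Process. Lett.* 111, 2011.

[12] M. R. Garey and D. S. Johnson. *Computers and Intractability*. Freeman, 1979.

[13] D. Kratsch, H.-O. Le, H. Müller, E. Prisner and D. Wagner. Additive tree spanners. *SIAM J. Discrete Math.* 17, 2003.

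[14] C. Liebchen and G. Wünsch. The zoo of tree spanner problems. *Discrete Appl. Math.* 156, 2008.

[15] L. Lovász. Coverings and colorings of hypergraphs. *Proc. 4th Southeastern Conference on Combinatorics, Graph Theory, and Computing*, 1973.

[16] H. Molter. Running-time lower bounds under FPT ≠ W[1]. arXiv:2611.26080, 2026.

[17] M. Naor, L. J. Schulman and A. Srinivasan. Splitters and near-optimal derandomization. *FOCS*, 1995.

[18] I. Papoutsakis. Tree 3-spanners of diameter at most 5. arXiv preprint, 2014.

[19] I. Papoutsakis. On approximating tree spanners that are breadth first search trees. *J. Comput. Syst. Sci.* 82, 2016.

[20] P. van 't Hof, D. Paulusma and G. J. Woeginger. Partitioning graphs into connected parts. *Theor. Comput. Sci.* 410, 2009.
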